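\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{notitle}[thm]{ }

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\spc}{\mathrm{spin}^c}
\newcommand{\SWF}{\mathrm{SWF}}

\begin{document}

\title[Cohomotopy invariants of irreducible four-manifolds]
{The stable cohomotopy refinement of Seiberg-Witten invariants is strict on irreducible four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The stable cohomotopy invariant of Bauer and Furuta is known to be stronger than the Seiberg-Witten invariant on connected sums. We show that it is stronger on irreducible manifolds as well. It detects infinitely many irreducible smooth structures on a closed four-manifold with fundamental group $\Z/2\times\Z/2$, although the Seiberg-Witten invariants of these manifolds and of all their covers vanish.
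\end{abstract}
\maketitle

\section{Introduction}

In 2002, Stefan Bauer and Mikio Furuta \cite{BF} showed that the monopole equations on a closed four-manifold determine more than a number. Suppose that $b_1=0$ and $b=b_+>1$, and fix a $\spc$-structure whose Dirac operator has complex index $d$. Their main theorem then provides a class
\[
[\mu]\in\pi^b_{\T}(*;\C^d)\cong\pi^{b-1}(\C P^{d-1})
\]
and a homomorphism $t$ from this group to $\Z$ which takes $[\mu]$ to the Seiberg-Witten invariant. The gain lies in the kernel of $t$.

In \cite{B2}, Bauer found nonzero elements of this kernel on connected sums of two, three and four almost complex manifolds; see also \cite{FKM,IS}. As far as we know, no manifold carrying such an element has been shown to be irreducible. This left room for the possibility that, on irreducible manifolds, the refinement is no refinement at all.

Irreducibility itself, when the fundamental group is finite, has been proved by means of the Seiberg-Witten invariants of the manifold or of a cover. See \cite{Stern} for the simply connected case and \cite{BSS1,BSS2,LT} for recent constructions with nontrivial groups. The manifolds in the following theorem are out of reach of that method.

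\begin{thm}\label{main}
Let $k\in\{1,2,3\}$ and let $b\ge 3k+3$ satisfy $b\equiv 3-k \bmod 4$. If $k=3$, assume $b\equiv 4\bmod 8$. Then there are infinitely many homeomorphic, pairwise non-diffeomorphic, closed oriented smooth four-manifolds $Z$ with $b_1=0$ and $b_+=b$ such that:
\begin{enumerate}
\item $Z$ is irreducible. Its fundamental group is the free product of $k$ copies of $G=\Z/2\times\Z/2$, and so is finite for $k=1$.
\item For some $\spc$-structure of expected dimension $k$, the class $[\mu]$ is a nonzero element in the kernel of $t$.
\item The integer valued Seiberg-Witten invariants of $Z$ and of all its finite covers vanish, for both orientations.
\end{enumerate}
\end{thm}

Here a manifold is called irreducible if in every smooth connected sum decomposition one summand is a homotopy sphere. The expected dimension is the number $k=2d-b-1$.

The pairs $(k,b)$ in the theorem are exactly those for which \cite{B2} gives nonzero classes on connected sums. For $k=1$ and $k=2$, the kernel of $t$ is $\Z/2$ if $b\equiv3-k\bmod4$ and is zero otherwise \cite[Lemma 3.5]{BF}. So in these dimensions the whole kernel is realized by irreducible manifolds, except possibly when $(k,b)$ is $(1,2)$ or $(2,5)$. In those two cases we know of no example, irreducible or not.

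The theorem stops short of the statement one would most like to have, namely the same with $Z$ simply connected. We can neither prove nor disprove that statement. Our argument needs a fundamental group with nonzero second homology, and $G$ is the smallest such group.

The case $k=1$, $b=6$ shows the mechanism. Hitchin \cite{Hitchin} found a free action of $G$ on the K3 surface whose quotient $N$ is negative definite of rank four. Remove two spheres of self-intersection $-2$ from $N$, and one such sphere from each of two homotopy K3 surfaces. The three pieces can be glued along their boundaries, which are real projective spaces. The result $Z$ has the same intersection form as the connected sum of the two homotopy K3 surfaces, and it inherits the nonzero invariants of that sum.

If the homotopy K3 surfaces have enough basic classes, these invariants force any connected sum decomposition of $Z$ to distribute two indecomposable lattices of rank $16$ among the summands. But a class pulled back from the cohomology of $G$ is nonzero on both lattices, so neither of them can belong to a simply connected summand. As $G$ is not a free product, one summand is simply connected, and nothing is left for it.

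The idea of reading off information on connected sum decompositions from the classes with nonzero invariant is taken from \cite{B2}. Surgery on several disjoint tori in a Kummer surface goes back to Gompf and Mrowka \cite{GM}. The analytic input is Manolescu's gluing theorem \cite{M2}. The new point is the use of Hitchin's manifold to tie the summands together.

The same device works in expected dimension zero. There it gives examples of a kind whose absence is pointed out in the introduction of \cite{BSS2}.

\begin{thm}\label{negative}
For every positive $b\equiv3\bmod4$ there are infinitely many homeomorphic, pairwise non-diffeomorphic, irreducible closed four-manifolds with fundamental group $G$ and $b_+=b$ which have nonzero Seiberg-Witten invariants and satisfy $2\chi+3\sigma=-2$.
\end{thm}

\section{Sums and stable homotopy}

Closed four-manifolds will be smooth, connected and oriented. Apart from the covers in \ref{main}(3), they will have $b_1=0$. Let $L(M)$ be the unimodular lattice $H_2(M;\Z)/\text{torsion}$. The first Chern class $c$ of a $\spc$-structure $\fs$ is regarded as an element of $L(M)$. Every characteristic vector occurs in this way. We put
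\[
b=b_+(M),\qquad d=\frac{c^2-\sigma(M)}8,\qquad k=2d-b-1 .
\]
The invariant $[\mu]=[\mu_{M,\fs}]$ is a stable $\T$-equivariant map $(\C^d)^+\to S^b$, where $\T$ is the circle group. It is defined for all $b\ge0$. Its sign will not matter.

The following facts are known.
\begin{itemize}
\item[(A)] The invariant of a connected sum is the smash product of the invariants of the summands \cite[Theorem 1.1]{B2}.
\item[(B)] If $b=0$, then $d\le0$ and $[\mu]$ is, up to sign, the class of the inclusion $S^0\to(\C^{-d})^+$ \cite[Lemma 3.8]{BF}. In particular, $[\mu]=\pm1$ if $b=d=0$.
\item[(C)] Suppose that each of $M_1,\dots,M_m$ has $b_+\equiv3\bmod4$ and carries a $\spc$-structure with $k=0$ and odd Seiberg-Witten invariant. Then $[\mu_{M_1}]\wedge\dots\wedge[\mu_{M_m}]$ is nonzero if $m\le3$. It is also nonzero if $m=4$ and $\sum b_+(M_i)\equiv4\bmod8$ \cite[Section 1 and Corollary 1.6]{B2}.
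\item[(D)] A monopole map which misses zero is nullhomotopic. So if $[\mu]\ne0$, the monopole equations have a solution for every metric. For fixed $k$ this happens for only finitely many $\spc$-structures \cite{Witten}. It also implies $c\cdot T=0$ for every embedded torus $T$ of self-intersection zero \cite{KM1}.
\item[(E)] The monopole maps of $\fs$ and of the conjugate structure $\bar\fs$ are complex conjugate. Hence their classes correspond under an automorphism of the group $\pi^b_\T(*;\C^d)$.
\end{itemize}

\begin{lem}\label{cyclic}
Let $b>0$. The group $\pi^b_\T(*;\C^d)$ vanishes if $k<0$. It is a quotient of the stable stem $\pi^{st}_k$ if $k\in\{0,1\}$.
\end{lem}

\begin{proof}
For $d\le0$, an element is represented by a map between representation spheres which raises dimension both on the fixed point sets and on the total spaces. Such a map is equivariantly nullhomotopic. For $d>0$, the sphere $(\C^d)^+$ is obtained from $(\C^{d-1})^+$ by attaching a free cell $\T\times D^{2d-1}$. This gives an exact sequence
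\[
\pi^{st}_k\to\pi^b_\T(*;\C^d)\to\pi^b_\T(*;\C^{d-1}),
\]
and both claims follow by induction on $d$.
\end{proof}

A connected sum decomposition leaves a trace on the set of classes with nonzero invariant.

\begin{lem}\label{flip}
Let $\fs=\fs'\#\fs''$ be a $\spc$-structure on $M=M'\#M''$ with $k\le3$ and $[\mu]\neq0$. Then $\bar\fs'\#\fs''$ or $\fs'\#\bar\fs''$ has nonzero invariant as well.
\end{lem}

\begin{proof}
By (A) it suffices to show that, for one of the two summands, conjugation changes the invariant at most by a sign. If one summand has $b_+=0$, this follows from (B).

Otherwise both expected dimensions $k'$ and $k''$ are nonnegative by \ref{cyclic}. Since $k'+k''=k-1\le2$, one of them is at most $1$. The corresponding group is a quotient of $\Z$ or of $\Z/2$, and it is $\Z$ or $0$ when that dimension is zero \cite[Section 1, Proposition 3.4 and Lemma 3.5]{BF}. So its only automorphisms are $\pm1$, and (E) applies.
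\end{proof}

We now turn to a different kind of sum. Let $S\subset M$ and $S'\subset M'$ be embedded spheres of self-intersection $-2$, with tubular neighbourhoods $D$ and $D'$. Both neighbourhoods have boundary $\R P^3$, which admits an orientation reversing diffeomorphism. Choose one, say $\varphi:\partial D\to\partial D'$. Let $M^\circ$ and $M'^\circ$ be the closures of the complements of $D$ and $D'$, and put
\[
M\star M'=M^\circ\cup_\varphi M'^\circ .
\]
The next statement is an analogue for $\R P^3$ of the permutation theorem in \cite{B2}. Compare the discussion of gluing along positive curvature in \cite{B3}.

\begin{prop}\label{exchange}
Let $M$ and $M'$ carry $\spc$-structures with $c\cdot S=0$ and $c'\cdot S'=\pm2$. Then their restrictions to $M^\circ$ and $M'^\circ$ glue to a $\spc$-structure on $M\star M'$, and
\[
[\mu_{M\star M'}]=\pm[\mu_M]\wedge[\mu_{M'}].
\]
\end{prop}

\begin{proof}
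The closed manifold $P=D\cup_\varphi D'$ is simply connected and negative definite of rank two. Its lattice therefore has an orthogonal basis $f_1,f_2$ of vectors of square $-1$, which we may choose so that $S=f_1-f_2$ and $S'=f_1+f_2$. The characteristic vectors $\pm(f_1+f_2)$ take the value $0$ on $S$ and the values $\mp2$ on $S'$.

A $\spc$-structure on $D$ or $D'$ is determined by the value of its Chern class on the sphere. So the given structures on $D$ and $D'$ are restrictions of a structure on $P$. In particular their boundary values match under $\varphi$, which proves the first claim. This structure on $P$ has $d=0$, and thus $[\mu_P]=\pm1$ by (B).

We use the following results of Manolescu \cite{M1}, \cite[Theorem 1]{M2}; see also \cite{Kh,KLS}. A rational homology three-sphere $Y$ with a $\spc$-structure has a $\T$-equivariant Floer spectrum $\SWF(Y)$. A compact $\spc$-manifold with $b_1=0$ and boundary $Y$ has a relative invariant, which is a stable map from a formally desuspended representation sphere to $\SWF(Y)$. The invariant of a closed manifold split along $Y$ is the smash product of the two relative invariants, followed by the duality map
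\[
\SWF(Y)\wedge\SWF(-Y)\to S^0 .
\]
If $Y$ has positive scalar curvature, then $\SWF(\pm Y)$ are themselves formally desuspended representation spheres.

For $Y=\R P^3$ the duality map is thus an equivalence of spheres, that is, $\pm1$. Each of the pieces $M^\circ$, $M'^\circ$, $D$, $D'$ defines a stable map between spheres. The invariant of each of the manifolds $M$, $M'$, $M\star M'$, $P$ is, up to sign, the smash product of the maps defined by its two pieces. Reordering the four factors gives
\[
[\mu_{M\star M'}]\wedge[\mu_P]=\pm[\mu_M]\wedge[\mu_{M'}].\qedhere
\]
\end{proof}

\section{The manifolds}

Both kinds of building block come from a Kummer construction. To resolve a cone over $\R P^3$ will mean to replace it by the disc bundle of Euler number $-2$ over the sphere. The zero section is called an exceptional sphere, and a lattice vector of square $-2$ is called a root.

The first block is Hitchin's manifold \cite{Hitchin}. Its description as a quotient of a Kummer surface is known, see for example \cite{BB}. We include it in order to exhibit the spheres.

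\begin{lem}\label{hitchin}
There is a closed four-manifold $N$ with fundamental group $G$ and the following properties.
\begin{enumerate}
\item The lattice $L(N)$ has a basis $e_1,\dots,e_4$ with $e_i\cdot e_j=-\delta_{ij}$.
\item The classes $e_1+e_2$ and $e_3+e_4$ are represented by disjoint embedded spheres $A$ and $A'$.
\item The class $w_2(N)$ is the pullback of a class $w\in H^2(G;\Z/2)$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the maps
\begin{align*}
\alpha(x)&=(x_1+\tfrac12,\;x_2,\;-x_3+\tfrac12,\;-x_4),\\
\beta(x)&=(x_1+\tfrac12,\;-x_2,\;x_3,\;-x_4+\tfrac12)
\end{align*}
of the torus $T^4=\R^4/\Z^4$. Together with $-1$ they generate a group $\Gamma\cong(\Z/2)^3$ which preserves the orientation. Each of the six elements $\pm\alpha$, $\pm\beta$, $\pm\alpha\beta$ translates one of the coordinates by $\frac12$. Hence $G=\Gamma/\pm1$ acts freely on $T^4/\pm1$, and $T^4/\Gamma$ has four singular points. Let $N$ be its resolution.

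The manifold $N$ has a regular cover with group $G$ which is the Kummer surface. This cover is simply connected and spin. So $\pi_1(N)=G$, and (3) follows from the exact sequence
\[
H^2(G;\Z/2)\to H^2(N;\Z/2)\to H^2(\widetilde N;\Z/2).
\]

The group $\Gamma$ acts on $dx_1,\dots,dx_4$ by four distinct nontrivial real characters. So there are no invariant classes in $H^1(T^4;\R)$ or $H^2(T^4;\R)$, and the four exceptional spheres form a basis of $H_2(N;\Q)$. A definite unimodular lattice of rank four is diagonal, which gives (1).

The roots of this lattice are the vectors $\pm e_i\pm e_j$. Two orthogonal roots have equal or disjoint supports. After reordering and changing signs, the four exceptional spheres therefore represent $e_1\pm e_2$ and $e_3\pm e_4$. This proves (2).
\end{proof}

Call a set of roots \emph{connected} if any two of them can be joined by a chain within the set in which consecutive members are not orthogonal.

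\begin{prop}\label{blocks}
For every even $n\ge2$ and every $r\ge1$ there is a simply connected spin four-manifold $X=X(n,r)$ with $b_+=2n-1$ and $\sigma=-8n$. It contains spheres $S^-,S^+$ of self-intersection $-2$ and tori $T_0,\dots,T_{2n-2}$ of self-intersection zero, all pairwise disjoint, such that the following hold.
\begin{enumerate}
\item The complement of $S^-\cup S^+$ is simply connected.
\item The tori form a basis of a primitive isotropic sublattice $I\subset L(X)$.
\item The negative definite lattice $\Lambda=I^\perp/I$ is rationally spanned by a connected set of roots. Each of $S^-,S^+$ has intersection number one with some element of $\Lambda$.
\item There are at least $2r+1$ classes in $I$ with odd Seiberg-Witten invariant, and the differences of such classes span $I\otimes\Q$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Sigma$ be the double cover of the two-sphere branched at $2n$ points: the south pole $z_0$, points $z_1,\dots,z_{2n-2}$ on the equator, and the north pole $z_{2n-1}$. We use the same names for their preimages. Let $h$ be the covering involution and let $S^1=\R/\Z$. The involution
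\[
(x,y,z)\mapsto(-x,-y,h(z))
\]
of $S^1\times S^1\times\Sigma$ has $8n$ fixed points. The resolution $E$ of the quotient is the simply connected elliptic surface $E(n)$. It has $b_+=2n-1$ and $\sigma=-8n$, and its Seiberg-Witten polynomial is $(t_0-t_0^{-1})^{n-2}$, where $t_0$ stands for the class of the fibre \cite[Lectures 1 and 2]{FS2}. Let $S^-$ and $S^+$ be the exceptional spheres over $(\frac12,0,z_0)$ and $(\frac12,0,z_1)$.

For $1\le i\le2n-1$, join $z_0$ to $z_i$ along a line of longitude which contains no other branch point in its interior. The preimage of this arc is an $h$-invariant circle $a_i\subset\Sigma$. For $1\le i\le 2n-2$, take the boundary of a thin neighbourhood of the line of longitude from $z_i$ to the north pole. It encloses two branch points and so lifts to a simple closed curve $\gamma_i\subset\Sigma$. This curve crosses $a_i$ once and misses $a_j$ for $j\ne i$, $j\le2n-2$.

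Choose a point $z_*\in\Sigma$ outside all the curves $a_i$, $\gamma_i$ and $h(\gamma_i)$, and distinct numbers $y_i\in(0,\frac12)$. The tori
\[
T_0=S^1\times S^1\times\{z_*\},\qquad T_i=S^1\times\{y_i\}\times\gamma_i\quad(1\le i\le 2n-2)
\]
and their images under the involution are pairwise disjoint and avoid the fixed points. So the $T_i$ embed disjointly in $E$ with trivial normal bundles, and $T_0$ is a fibre.

Next consider the invariant surfaces
\begin{gather*}
Q_0=\{0\}\times\{0\}\times\Sigma,\qquad Q_i=\{0\}\times S^1\times a_i\quad(1\le i\le2n-2),\\
C_i=S^1\times S^1\times\{z_i\}\quad(0\le i\le2n-1),\\
R_i=S^1\times\{0\}\times a_i\quad(1\le i\le2n-1).
\end{gather*}
The quotient of each is a sphere through some of the cone points. At such a point it meets the link $\R P^3$ in a loop homotopic to the boundary of a fibre of the disc bundle. Capping off by this homotopy and the fibre, we obtain possibly singular spheres in $E$, denoted by the same letters. Each of them meets the exceptional spheres over its fixed points once and misses the other exceptional spheres.

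The sphere $Q_i$ meets $T_i$ transversally in one point and misses the other tori as well as $S^\pm$. The spheres $C_i$ and $R_i$ miss all the tori. The sphere $C_0$ meets $S^-$ once and misses $S^+$, and for $C_1$ it is the other way round. So all meridians of the tori and of $S^\pm$ are nullhomotopic in the complement $V$ of these surfaces. Hence $V$ is simply connected.

Let $X$ be obtained from $E$ by knot surgery \cite{FS1} on every $T_i$, using the $(2,2r+1)$ torus knot. That is, a neighbourhood of $T_i$ is replaced by the product of a circle and the knot exterior, with the longitude of the knot matched to the meridian of $T_i$. We write $T_i$ for a parallel copy of the torus, which survives in $X$. Euler number and signature are unchanged.

The fundamental group of each new piece is normally generated by that of its boundary. So (1) holds and $X$ is simply connected. The punctured sphere $Q_i$, completed by a Seifert surface, has intersection number $\pm\delta_{ij}$ with $T_j$. This proves (2). As $I$ has rank $b_+$, the lattice $\Lambda$ is negative definite of rank $8n$.

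The exceptional spheres and the spheres $C_i$, $R_i$ persist in $X$ and lie in $I^\perp$. The $8n$ exceptional spheres are orthogonal roots and thus span $\Lambda\otimes\Q$. Each $C_i$ and each $R_i$ comes from a torus of self-intersection zero through four fixed points. Its class is therefore the sum of a rational class of square zero, orthogonal to all exceptional spheres, and $-\frac12$ times four exceptional spheres. So it is a root. The root $C_i$ connects the four exceptional spheres over $z_i$, and $R_i$ connects two of these to two of those over $z_0$. Since $C_0\cdot S^-=C_1\cdot S^+=1$, this proves (3).

Knot surgery on a homologically essential torus of self-intersection zero multiplies the Seiberg-Witten polynomial by the Alexander polynomial of the knot. This is the theorem of Fintushel and Stern \cite{FS1}. That no cusp neighbourhood is needed follows from \cite{MT,Taubes}; see also \cite{FS2}. With $t_i$ standing for the class of $T_i$, the polynomial of $X$ is thus
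\[
(t_0-t_0^{-1})^{n-2}\prod_{i=0}^{2n-2}\Delta(t_i^2),\qquad
\Delta(s)=\sum_{j=-r}^r(-1)^{r-j}s^j .
\]
Modulo $2$, this is a product of Laurent polynomials in separate variables. Each of them has at least two terms, and the one in $t_1$ has $2r+1$ terms. This gives (4). Finally, all exponents are even. So there is a characteristic vector divisible by $2$, and $X$ is spin.
\end{proof}

Now let $k$ and $b$ be as in \ref{main}. The assumptions allow us to write
\[
b=\sum_{i=1}^{k+1}(2n_i-1)
\]
with even integers $n_i\ge2$. Put $X_1=X(n_1,r)$ and $X_i=X(n_i,1)$ for $i>1$, and let $N_1,\dots,N_k$ be copies of $N$. Define
\[
Z=Z_r=X_1\star N_1\star X_2\star\dots\star N_k\star X_{k+1},
\]
where $S^+_j\subset X_j$ is matched with $A\subset N_j$, and $A'\subset N_j$ is matched with $S^-_{j+1}\subset X_{j+1}$. The pieces of $Z$ will be denoted by $X_i^\circ$ and $N_j^\circ$.

The pieces $X_i^\circ$ are simply connected by \ref{blocks}(1), as are the disc bundles removed from $N_j$. So van Kampen's theorem gives
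\[
\pi_1(Z)=G_1*\dots*G_k,\qquad G_j=\pi_1(N_j)=G .
\]
Let $p_j:\pi_1(Z)\to G_j$ be the projection. Pulling back the class $w$ of \ref{hitchin} along $p_j$ gives a class in $H^2(Z;\Z/2)$. Evaluation of this class is a homomorphism
\[
u_j:H_2(Z;\Z)\to\Z/2 .
\]

\begin{lem}\label{lattice}
There is an isometry $L(Z)\cong\bigoplus_iL(X_i)$ which is the obvious map on classes supported in the $X_i^\circ$. The homomorphism $u_j$ vanishes on torsion, and on $L(Z)$ it is given by
\[
u_j(x)=x\cdot(S_j^++S_{j+1}^-)\bmod2 .
\]
\end{lem}

\begin{proof}
Fix lifts of $e_1$ and $e_3$ to $H_2(N;\Z)$, and let $x\in H_2(X_i;\Z)$. Restrict $x$ to a relative class in $X_i^\circ$. Likewise, restrict $-(x\cdot S_i^+)e_1$ to $N_i^\circ$ and $-(x\cdot S_i^-)e_3$ to $N_{i-1}^\circ$, whenever these pieces exist. On the remaining pieces take zero.

The boundary of a restricted class in $H_1(\R P^3)=\Z/2$ is its intersection number with the removed sphere, modulo $2$. So all boundaries match. Since $H_2(\R P^3)=0$, the relative classes patch to a unique class $\hat x\in H_2(Z;\Z)$.

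Rationally, $H_2(Z)$ is the orthogonal sum of the homology groups of the pieces, and restriction to a piece is an orthogonal projection. The group $H_2(N_j^\circ;\Q)$ has as a basis the orthogonal roots $e_1-e_2$ and $e_3-e_4$, and $e_1$ and $e_3$ project to halves of these. So $x\mapsto\hat x$ is the map which replaces $S_j^+$ by $e_1-e_2$ and $S_{j+1}^-$ by $e_3-e_4$, both taken in $N_j^\circ$, and which is the identity on the orthogonal complement of these spheres. It is thus an isometric embedding of unimodular lattices of the same rank, and hence bijective.

Let $\hat N$ be obtained from $N_j$ by collapsing the neighbourhoods of $A$ and $A'$ to two points. Then $\pi_1(\hat N)=G$, and the collapsing map $Z\to\hat N$ induces $p_j$. So $u_j$ factors through
\[
H_2(\hat N;\Z)=H_2(N;\Z)/\langle A,A'\rangle .
\]
By \ref{hitchin}(3) and Wu's formula, it is given there by $y\mapsto y\cdot y\bmod2$.

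The classes $A$ and $A'$ span a primitive sublattice of $L(N)$. Hence every torsion element of $H_2(\hat N;\Z)$ is represented by a torsion element of $H_2(N;\Z)$, and $u_j$ vanishes on torsion. Finally, the image of $\hat x$ in $H_2(\hat N;\Z)$ is $-(x\cdot S_j^+)e_1$ if $i=j$, it is $-(x\cdot S_{j+1}^-)e_3$ if $i=j+1$, and it is zero otherwise. This gives the formula.
\end{proof}

In particular, $b_+(Z)=b$. Let $I_i$ and $\Lambda_i$ be the lattices which \ref{blocks} associates to $X_i$. From now on we write
\[
I=\bigoplus_i I_i\subset L(Z),\qquad\Lambda=I^\perp/I=\bigoplus_i\Lambda_i .
\]
The sublattice $I$ is primitive, isotropic, and spanned by embedded tori of self-intersection zero. The lattice $\Lambda$ is even and negative definite.

As $\sigma(Z)=-8\sum n_i$, a $\spc$-structure on $Z$ has expected dimension $k$ if and only if $c^2=0$. Let $\CB\subset L(Z)$ be the set of Chern classes of those $\spc$-structures of expected dimension $k$ for which $[\mu]\ne0$.

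\begin{prop}\label{basic}
The set $\CB$ is finite and has at least $2r+1$ elements. It is contained in $I$ and spans $I\otimes\Q$.
\end{prop}

\begin{proof}
By (D), the set $\CB$ is finite and contained in $I^\perp$. Its elements have square zero and $\Lambda$ is definite, so $\CB\subset I$.

For each $i$ choose a class $c_i\in I_i$ with odd Seiberg-Witten invariant. The corresponding $\spc$-structure on $X_i$ has expected dimension zero, and $c_i\cdot S_i^\pm=0$. On each $N_j$ choose a $\spc$-structure with Chern class $e_1+e_2+e_3+e_4$. This class takes the value $-2$ on $A$ and on $A'$. It has $d=0$, so its invariant is $\pm1$ by (B).

Applying \ref{exchange} to each of the $2k$ sums in turn, we obtain a $\spc$-structure on $Z$ with
\[
[\mu_Z]=\pm[\mu_{X_1}]\wedge\dots\wedge[\mu_{X_{k+1}}].
\]
This product is nonzero by (C). The class $e_1+e_2+e_3+e_4=A+A'$ restricts rationally to zero on $N_j^\circ$, so the Chern class of the glued structure is $\sum c_i$. Thus $\CB$ contains all such sums, and the remaining claims follow from \ref{blocks}(4).
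\end{proof}

\section{Irreducibility}

\begin{thm}\label{irreducible}
The manifold $Z$ is irreducible.
\end{thm}

\begin{proof}
Suppose that $Z=Z'\#Z''$. Write $L(Z)=L'\oplus L''$ and $\pi_1(Z)=\pi'*\pi''$ for the induced decompositions.

We first look at the lattice. Let $c=c'+c''$ be an element of $\CB$. By \ref{flip}, one of the classes $\pm(c'-c'')$ belongs to $\CB$ too. So by \ref{basic}, both $c'$ and $c''$ lie in $I\otimes\Q$. As $\CB$ spans $I\otimes\Q$ and $I$ is primitive, it follows that
\[
I=I'\oplus I'',\qquad I'=I\cap L',\quad I''=I\cap L''.
\]
Consequently there is an orthogonal decomposition
\[
\Lambda=\Lambda'\oplus\Lambda'',
\]
where $\Lambda'$ is the quotient by $I'$ of the orthogonal complement of $I'$ in $L'$, and $\Lambda''$ is defined in the same way. Passing from $L'$ to $\Lambda'$ does not change the signature. Thus
\[
\sigma(Z')=-\operatorname{rank}\Lambda'.
\]
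Since $\Lambda$ is even and definite, every root lies in $\Lambda'$ or in $\Lambda''$. Two roots which are not orthogonal lie in the same summand. So by \ref{blocks}(3), each $\Lambda_i$ is contained in $\Lambda'$ or in $\Lambda''$.

Next we look at the fundamental group. A finite subgroup of a free product is conjugate to a subgroup of one of the factors. Let $J'$ be the set of those $j$ for which $G_j$ is conjugate to a subgroup of $\pi'$, and let $J''$ be its complement in $\{1,\dots,k\}$. The retraction $\pi_1(Z)\to\pi'$ kills $G_j$ for $j\in J''$, and maps $G_j$ onto a conjugate of $G_j$ for $j\in J'$. Hence $\pi'$ is generated by conjugates of the groups $G_j$ with $j\in J'$. The corresponding statement holds for $\pi''$.

Now we compare the two decompositions. By \ref{lattice}, the homomorphism $u_j$ vanishes on $I$ and so descends to $\Lambda$. By \ref{lattice} and \ref{blocks}(3), it is nonzero both on $\Lambda_j$ and on $\Lambda_{j+1}$. If $j\in J''$, then $p_j$ is trivial on $\pi'$. So $u_j$ vanishes on $L'$, and hence on $\Lambda'$. Therefore $\Lambda_j$ and $\Lambda_{j+1}$ are both contained in $\Lambda''$. In the same way, both are contained in $\Lambda'$ if $j\in J'$.

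It follows that all the lattices $\Lambda_1,\dots,\Lambda_{k+1}$ lie in the same summand, say in $\Lambda''$, and that $J'$ is then empty. So $Z'$ is simply connected and $\sigma(Z')=0$.

Finally, take a $\spc$-structure with nonzero invariant and Chern class $c\in\CB$. By (A), its restriction to $Z'$ has nonzero invariant. The Chern class $c'\in I'$ of this restriction has square zero, so its Dirac index is zero. By \ref{cyclic}, this is impossible if $b_+(Z')>0$. Hence $b_2(Z')=0$, and $Z'$ is a homotopy sphere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Statement (1) holds for every $Z_r$ by \ref{irreducible}.

For (3), we use the vanishing theorem for Seiberg-Witten invariants \cite{Witten}, \cite[Section 3.11]{KM2}. It says that these invariants are zero on a closed manifold which is separated, by a rational homology sphere of positive scalar curvature, into two parts with $b_+>0$. The simply connected pieces $X_1^\circ$ and $X_2^\circ$ lift to any connected finite cover of $Z_r$. The boundary of a lift of $X_1^\circ$ is a copy of $\R P^3$, which separates this lift from the lifts of $X_2^\circ$. Both pieces have $b_+>0$ and $b_->0$. So the vanishing theorem applies for both orientations.

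Statement (2) follows from \ref{basic} and (3).

It remains to let $r$ vary. The signature of $Z_r$ is nonzero and independent of $r$, so any diffeomorphism between two of these manifolds preserves orientations. It therefore preserves the cardinality of $\CB$. By \ref{basic}, this cardinality is finite for each $r$ and unbounded as $r$ grows. So infinitely many diffeomorphism types occur.

Only the piece $X_1^\circ$ depends on $r$. It is simply connected with boundary $\R P^3$. Its intersection form has fixed rank and determinant $\pm2$, which leaves finitely many possibilities. Boyer \cite{Boyer} has shown that there are only finitely many oriented homeomorphism types of compact simply connected four-manifolds with a given connected boundary and a given intersection form. Moreover, $\R P^3$ has only finitely many isotopy classes of homeomorphisms \cite{Bonahon}. So the manifolds $Z_r$ fall into finitely many homeomorphism types, and one of these contains infinitely many diffeomorphism types.
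\end{proof}

\begin{notitle}{\bf Remarks.}\end{notitle}
\begin{itemize}
\item The manifold $Z$ satisfies $2\chi+3\sigma=-4k$. For odd $k$, both $b_+$ and $b_-$ are even, so $Z$ admits no almost complex structure with either orientation. The smallest examples have $\pi_1=G$, $b_+=6$ and $b_-=38$.
\item The choice of tori in \ref{blocks} matters. The proof of \ref{irreducible} would break down if the lattices $\Lambda_i$ were sums of copies of $E_8$. Those copies on which all $u_j$ vanish could then be assigned to a simply connected summand.
\end{itemize}

We close with the case of expected dimension zero, in which only one of the two spheres in $N$ is used.

\begin{proof}[Proof of Theorem \ref{negative}]
Write $b=2n-1$ and let $Z=X(n,r)\star N$, where $S^+$ is matched with $A$. Then $\pi_1(Z)=G$. The proof of \ref{lattice} shows that
\[
L(Z)\cong L(X)\oplus\Z e_3\oplus\Z e_4 ,
\]
and that the pullback $u$ of $w$ vanishes on torsion and is given by
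\[
u(x)=x\cdot(S^++e_3+e_4)\bmod2 .
\]
In particular, $2\chi+3\sigma=-2$. Let $I$ and $\Lambda$ be the lattices of $X=X(n,r)$. Let $\CB$ be the finite set of Chern classes of $\spc$-structures on $Z$ with $k=0$ and $[\mu]\ne0$.

Apply \ref{exchange} to a class $c\in I$ with odd Seiberg-Witten invariant and to the classes $e_1+e_2\pm e_3\pm e_4$ on $N$. The resulting structures on $Z$ have Chern classes $c\pm e_3\pm e_4$ and, up to sign, the same cohomotopy invariant as $c$. So their Seiberg-Witten invariants are odd, and these classes belong to $\CB$. Conversely, an element of $\CB$ is characteristic, has square $-2$, and is orthogonal to $I$ by (D). Hence it lies in $I\pm e_3\pm e_4$. It follows that $\CB$ has at least $2r+1$ elements and spans $(I\oplus\Z e_3\oplus\Z e_4)\otimes\Q$.

Suppose that $Z=Z'\#Z''$. As $G$ is not a nontrivial free product, we may assume that $Z'$ is simply connected. By \ref{flip}, the span of $\CB$ splits according to $L'\oplus L''$. So does its radical $I\otimes\Q$. As before, we obtain an orthogonal decomposition
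\[
I^\perp/I=\Lambda\oplus\Z e_3\oplus\Z e_4=\Lambda'\oplus\Lambda''.
\]
The only vectors of square $-1$ in this lattice are $\pm e_3$ and $\pm e_4$, and each of them lies in $\Lambda'$ or in $\Lambda''$. A root of $\Lambda$ is not a sum of two such vectors, so it too lies in $\Lambda'$ or in $\Lambda''$. By \ref{blocks}(3), the same holds for all of $\Lambda$.

The homomorphism $u$ vanishes on $\Lambda'$, but it is nonzero on each of $\Lambda$, $\Z e_3$ and $\Z e_4$. Hence $\Lambda'=0$ and $\sigma(Z')=0$. The component in $L'$ of any element of $\CB$ is orthogonal to $I'$. It therefore lies in $I'$ and has square zero. By (A) and \ref{cyclic} we get $b_+(Z')=0$, so $Z'$ is a homotopy sphere.

Infinitely many homeomorphic, pairwise non-diffeomorphic examples are obtained by varying $r$, as in the proof of Theorem \ref{main}.
\end{proof}

\end{document}
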